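\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\a{\alpha}\def\g{\gamma}\def\e{\varepsilon}\def\w{\wedge}
\def\ome{\omega}\def\Ome{\Omega}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\J{{\mathcal J}}\def\sJ{{\mathsf J}}\def\h{{\mathbf h}}
\def\L{{\mathcal L}}\def\E{{\mathcal E}}\def\X{{\mathcal X}}
\def\Q{{\mathcal Q}}\def\Dir{{\mathcal D}}
\def\cS{{\mathcal S}}\def\cO{{\mathcal O}}
\def\vol{{\rm vol}}\def\AdS{{\rm AdS}_5}

\title{Generalized Ricci form and supersymmetric $\AdS$ vacua\\ over del Pezzo surfaces}
\author{Claude}
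\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A del Pezzo surface need not be K\"ahler--Einstein, so it need not be the base of a regular Sasaki--Einstein manifold. We show that this obstruction disappears in generalized geometry. For every del Pezzo surface, the circle bundle of the canonical bundle carries smooth supersymmetric $\AdS$ solutions of type IIB supergravity, with three-form flux, whose Reeb field rotates the fibres. Goto's generalized Ricci form reduces the equations to one scalar equation on the surface. We solve it far from the Sasaki--Einstein regime, by gluing a Tian--Yau space to an explicit solution with flux. No continuous symmetry of the surface is assumed. For the blow-up of $\mathbb CP^2$ at one or two points, the resulting Reeb flow is not that of any Sasaki--Einstein metric.
\end{abstract}

\section{Introduction}
Let $S$ be a del Pezzo surface and $Y$ the unit circle bundle of $K_S$. A Sasaki--Einstein metric on $Y$ gives a supersymmetric solution $\AdS\times Y$ of type IIB supergravity whose only flux is the five-form. If the Reeb field rotates the fibres, such a metric amounts to a K\"ahler--Einstein metric on $S$. The following is classical.

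\begin{theorem}[\cite{Ma}, \cite{Ti}]\label{th:tian}
A del Pezzo surface is K\"ahler--Einstein if and only if it is not the blow-up of $\mathbb CP^2$ at one or two points.
\end{theorem}

When all fluxes are allowed, a supersymmetric $\AdS$ solution is described by two pure spinors on the cone over $Y$ \cite{GMSW}, \cite{GGPSW}. Gabella and Sparks \cite{GS} developed this generalized Sasaki--Einstein geometry. Since explicit solutions require much symmetry, they raised the problem of proving existence theorems for it. Our purpose is to solve the existence problem over every del Pezzo surface.

The starting point is an idea of Goto \cite{Go}. He defines a Ricci form without any connection, by differentiating the ratio of the norms of two pure spinors, and he identifies its trace with a moment map by pairing it with variations. We apply his formula when the second spinor is not closed. Let $e^{\a+i\g}$ be a closed pure spinor on a four-manifold, with $\a\w\g=0$ and $v=\a^2-\g^2>0$. Write $\L_g$ for the Lie derivative along the $\g$-Hamiltonian vector field of a function $g$, and put
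$$
h=\log\frac{\g^2}{v},\qquad A_1=\L_h\a,\qquad U=\frac{A_1^2}{v}.
$$
Up to sign, $A_1$ is Goto's generalized Ricci form. The supergravity equations turn out to follow from the single scalar equation
$$
(\L_h^2A_1+3\L_U\a)\w A_1=0 .
$$
The analogue of the moment map pairing turns its linearization into a quadratic form, which we prove to be coercive on our approximate solutions. The result is as follows.

\begin{theorem}\label{th:main}
Let $S$ be a del Pezzo surface, $Z\subset S$ a smooth anticanonical curve, and $\Ome$ a meromorphic $2$-form with polar divisor $Z$. For every sufficiently small $\e>0$ there is a smooth, source-free, supersymmetric solution of type IIB supergravity on a warped product $\AdS\times Y$ with the following properties.
\begin{enumerate}
\item The Reeb field rotates the fibres of $Y\to S$.
\item The D3-brane charge and the three-form flux are nonzero.
\item The forms $(\a,\,\e^{-2}\g,\,-\e^{-1}A_1)$ converge, locally uniformly on $S\setminus Z$ as $\e\to0$, to the hyperk\"ahler triple $(\Re\Ome,\Im\Ome,\ome_0)$ of the Tian--Yau metric.
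\end{enumerate}
\end{theorem}

Every del Pezzo surface contains a smooth anticanonical curve, so there are no exceptions.

Section 2 recalls the pure spinor equations, and Section 3 reduces them to the scalar equation. Section 4 describes the two pieces of the construction, which are joined in Section 5. Section 6 contains the main estimate. The theorem is proved in Section 7, and examples are given in Section 8.

To our knowledge, the smooth compact solutions with three-form flux in the literature are, up to dualities and quotients, the Pilch--Warner solution \cite{PW}, the Lunin--Maldacena deformations of toric solutions \cite{LM}, and a cohomogeneity one family found numerically \cite{HPRW}. General marginal deformations of Sasaki--Einstein solutions were studied to low order in \cite{AKY}, \cite{AGGPW}. Ashmore, Petrini, Tasker and Waldram \cite{APTW} gave a formal continuity argument for their existence near a given Sasaki--Einstein solution. Theorem \ref{th:main} does not start from such a solution, and it applies when there is none with the given Reeb field.

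The local system $\E=0$ of Section 3 is, up to normalization, the symplectic triple system of \cite{GS}. What we add there is its extension across $Z$ and its reduction to one equation. The use of definite triples of $2$-forms follows Donaldson \cite{Do}. The shape of the gluing was suggested by Biquard and Guenancia \cite{BG}, who found the Tian--Yau space as a bubble of K\"ahler--Einstein metrics with small cone angle.

\section{Pure spinors and supersymmetric $\AdS$ solutions}
We refer to \cite{Gu} for generalized complex geometry. A section $V+\zeta$ of $T\oplus T^*$ acts on forms by $i_V+\zeta\w$, and $\langle\ ,\ \rangle$ denotes the Mukai pairing. A nondegenerate pure spinor $\Phi$ on a six-manifold $\X$ defines an almost generalized complex structure $\J_\Phi$. We denote its action on forms by $\sJ$, normalized by $\sJ\Phi=3i\Phi$.

If $d\Phi=0$, then $d^\J=[d,\sJ]$ satisfies $(d^\J)^2=0$ and $dd^\J=-d^\J d$. For a real function $g$, the operator $[d^\J,g]=[dg,\sJ]$ is the action of a real section $\h_g$ of $T\oplus T^*$. This section satisfies $[\sJ,\h_g]=dg$ and is characterized by
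\begin{equation}\label{eq:hg}
(dg+i\h_g)\cdot\Phi=0 .
\end{equation}

A second nondegenerate pure spinor $\Psi$ is \emph{compatible} with $\Phi$ if $\sJ\Psi=0$ and $\J_\Phi\J_\Psi$ is definite. The two eigenbundles of $\J_\Phi\J_\Psi$ are then the graphs of $B\pm g_\X$, where $g_\X$ is a Riemannian metric and $B$ is a $2$-form.

\begin{theorem}[\cite{GMPT}, {\cite[(3.1)]{To}}, \cite{KT}]\label{th:susy}
Let $\Phi$ be odd, $\Psi$ even and compatible with $\Phi$, and $A$ a function. Suppose that $\langle\Phi,\bar\Phi\rangle$ is a constant multiple of $e^{6A}\langle\Psi,\bar\Psi\rangle$ and that
\begin{equation}\label{eq:susy}
d\Phi=0,\qquad d(e^{2A}\Im\Psi)=0,\qquad dd^\J\Re\Psi=0 .
\end{equation}
Then $e^{2A}g_{\mathbb R^{1,3}}+g_\X$ is the string frame metric of a supersymmetric, source-free solution of type IIB supergravity. Up to constants and sign conventions, the NS flux is $dB$, the dilaton is $-\log\|\Psi\|$, and the internal RR flux is $e^{B}\w d^\J\Re\Psi$.
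\end{theorem}

In the notation of \cite{To}, $\Phi_1$ is a constant multiple of $\Phi$ or $\bar\Phi$, and $\Phi_2=-ie^{3A}\Psi$.

Now let $\X=\mathbb R_+\times Y$ with radial coordinate $r$. Suppose that $\Phi,\Psi,e^A$ are homogeneous of degrees $3,0,1$, and that
\begin{equation}\label{eq:ads}
g_\X(r\partial_r,\cdot)=r^{-2}e^{2A}\,d\log r,\qquad i_{\partial_r}B=0,\qquad i_{\partial_r}d^\J\Re\Psi=0 .
\end{equation}
Then the metric is $r^{-2}e^{2A}(r^2g_{\mathbb R^{1,3}}+dr^2/r^2)+g_Y$. The dilaton and the internal fluxes are pulled back from $Y$. The remaining RR fluxes, their Hodge duals, are products of $\vol_{\AdS}$ with forms on $Y$. Thus we have a supersymmetric $\AdS$ solution. Its \emph{Reeb field} is $\J_\Phi(r\partial_r)$, up to sign \cite{GGPSW}.

\section{Generalized Ricci form and the scalar equation}
Let $Z$ be a flat torus with local coordinate $z=p+iq$. Let $\Sigma\to Z$ be a circle bundle with a connection form $\theta$ of period $2\pi$ such that $d\theta=n\,dp\w dq$, where $n>0$ is constant. We write the associated line bundle as $(\mathbb R_t\times\Sigma)\cup Z$, with fibre norm $e^{-t}$. It carries the meromorphic form
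$$
\Ome_0=(dp+i\,dq)\w(dt+i\theta),
$$
which is $-dz\w dw/w$ in local holomorphic coordinates. Let $\partial_t,R,P,Q$ be the frame dual to $dt,\theta,dp,dq$, and put $\vol=dt\w\theta\w dp\w dq$.

Consider a closed connected oriented four-manifold $S$ containing a neighbourhood of the zero section $Z$. Let $\a,\g$ be closed real $2$-forms on $S\setminus Z$ such that
\begin{itemize}
\item $\g^2>0$ and $\a\w\g=0$;
\item near $Z$, we have $\g=\Im\Ome_0$, and $\a-\Re\Ome_0$ extends smoothly across $Z$;
\item $v=\a^2-\g^2$ extends to a positive volume form on $S$.
\end{itemize}
Define $X_g$ by $i_{X_g}\g=dg$, and let $\L_g$ be the Lie derivative along $X_g$. Put
$$
h=\log(\g^2/v),\qquad X=X_h,\qquad D=\L_h,\qquad A_j=D^j\a .
$$
With $d^c=i(\bar\partial-\partial)$, we have near $Z$
\begin{equation}\label{eq:Xg}
X_g=g_tQ-(Qg)\partial_t+(Rg)P-(Pg)R,\qquad i_{X_g}\Re\Ome_0=-d^cg .
\end{equation}
The bivector $\g^{-1}$ is smooth on $S$ and vanishes on $Z$. So for $g\in C^\infty(S)$ both $X_g$ and $i_{X_g}\a$ are smooth, and $X_g=0$ on $Z$. Moreover $h-2t$ is smooth, $X_t=Q$, and $i_Q\Re\Ome_0=-\theta$. Hence $X$ is smooth and tangent to $Z$, and $A_j$ is smooth on $S$ for $j\ge1$.

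The form $A_1=d\,i_X\a$ is, up to sign, the generalized Ricci form of \cite[\S10]{Go}, with $v$ in place of the volume form of the second spinor.

\begin{definition}
The pair $(\a,\g)$ is \emph{admissible} if $A_1^2>0$ on $S$. We then put
$$
U=A_1^2/v,\qquad \Xi=i_XA_2+3\,i_{X_U}\a,\qquad \E=d\Xi=A_3+3\L_U\a .
$$
\end{definition}

\begin{lemma}\label{lem:scalar}
Let $(\a,\g)$ be admissible. The span of $\a,\g,A_1$ extends across $Z$ as the bundle $\Lambda^+$ of a conformal structure on $S$. We have $\E\w\a=\E\w\g=0$, and $\E=0$ if and only if $\E\w A_1=0$.
\end{lemma}
\begin{proof}
Each $\L_g$ preserves $\g$, so $A_j\w\g=\E\w\g=0$. From $v=e^{-h}\g^2$ and $X_gh=-Dg$ we get
\begin{equation}\label{eq:div}
\L_g(\a^2)=\L_gv=(Dg)\,v .
\end{equation}
Taking $g=h$ gives $\a\w A_1=0$. Applying $D$ twice to this gives $\a\w A_2=-Uv$ and $\a\w A_3=-\frac32(DU)v$. Since $\a\w\L_U\a=\frac12(DU)v$, we obtain $\E\w\a=0$.

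The forms $\a,\g,A_1$ are orthogonal and have positive squares. Near $Z$, the plane of $\a,\g$ is spanned by the real and imaginary parts of the smooth form $w(\a+i\g)$, which equals $-dz\w dw$ on $Z$. This proves the first claim. If $\E\w A_1=0$, then $\E$ is exact and anti-self-dual, so it vanishes.
\end{proof}

Let $\a'$ be the positive multiple of $\a$ with $\a'^2=\g^2$. Let $J$ be the almost complex structure for which $\a'+i\g$ has type $(2,0)$. As in (\ref{eq:Xg}), $i_{X_g}\a'=-d^c_Jg$. Hence the nondegenerate $(1,1)$-form $-A_1$ is semipositive at a minimum of $h$. It is therefore $J$-positive everywhere. In particular
\begin{equation}\label{eq:dir}
\Dir(g):=-\int_Sg\,A_1\w\L_g\a=\int_Sdg\w i_{X_g}\a\w A_1
\end{equation}
is a Dirichlet form, and $g\mapsto A_1\w\L_g\a$ is elliptic on $S$.

\begin{proposition}\label{prop:lift}
Let $(\a,\g)$ be admissible with $\E=0$. Let $Y$ be the circle bundle of the dual of the line bundle associated with $Z$. Then there is a supersymmetric solution on $\AdS\times Y$, with nonzero D3-brane charge, whose Reeb field rotates the fibres.
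\end{proposition}
\begin{proof}
Let $\X$ be the dual line bundle with its zero section removed. The section defining $Z$ gives a fibrewise linear function $f$ on $\X$. Near $Z$ we have $f=ww'$, where $w'$ is a holomorphic fibre coordinate. Normalize the generators $r\partial_r$ and $\xi$ of the $\mathbb C^*$-action by $r\partial_rf=3f$ and $\xi f=3if$. Put
$$
\Phi=df\w e^{\a+i\g},\qquad \log r=\tfrac13\log|f|+\tfrac16h .
$$
The function $\log r$ is smooth on $\X$. Near $Z$ we have
$$\Phi=e^{\a-\Re\Ome_0}\w(df-dw'\w dz\w dw).$$
So $\Phi$ is a smooth, closed, nondegenerate pure spinor on $\X$.

All objects below are smooth on $\X$, so it suffices to check identities on $\{f\ne0\}=\mathbb C^*\times(S\setminus Z)$. There $\J_\Phi$ is a product structure. Put $\nu=d\log r$. By (\ref{eq:hg}), for $g\in C^\infty(S)$,
$$
\h_g=X_g-i_{X_g}\a,\qquad \h:=\h_{\log r}=\tfrac16X+\eta,\qquad \eta=\tfrac13d\arg f-\tfrac16i_X\a .
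$$
The operators $\nu$ and $\h$ anticommute and have square zero, and $\nu\h$ commutes with $\sJ$. Define
$$
\ome=-A_1/12=\tfrac12d\eta,\qquad u=\ome^2/v=U/144,\qquad k=1-v/2,
$$
$$
\psi=u\,e^{iu^{-1/2}\ome}=uk+iu^{1/2}\ome,\qquad \Psi=e^{iu^{-1/2}\nu\h}\cdot\psi,\qquad e^{2A}=r^2u^{-1/2}.
$$

\emph{Compatibility.} The spinor $\Psi$ is pure. The forms $k$ and $\ome$ are Mukai-orthogonal to $e^{\a\pm i\g}$, so $\sJ k=\sJ\ome=0$. Hence $\sJ\Psi=0$. Up to nonzero constants,
$$
\langle\Phi,\bar\Phi\rangle=r^6\,\nu\w\eta\w v,\qquad \langle\Psi,\bar\Psi\rangle=u^{3/2}\,\nu\w\eta\w v .
$$
This gives nondegeneracy and the condition on norms.

Definiteness can be checked at one point, and we choose a point over a minimum of $h$. There $X=0$, and $\Phi,\Psi$ are proportional to $(\nu+i\eta)\w e^{\a+i\g}$ and $\exp(iu^{-1/2}(\nu\w\eta+\ome))$. Multiply $\g$ by a factor tending to $\infty$, and rescale $\a$ so that $\a^2-\g^2$ stays fixed. The two structures still commute. They converge to the pair defined by $(\nu+i\eta)\w(\a'+i\g)$ and a positive $(1,1)$-form. This is a K\"ahler pair, so it is definite, and hence so is the original pair.

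\emph{The equations.} Put $\Theta=d\h+\h d=\frac16D+2\ome\w$. It commutes with $\h$, and $\Theta k=2\ome$. Thus
$$
e^{2A}\Im\Psi=r^2(\ome+\nu\h k)=\tfrac12d(r^2\h k)
$$
is closed. Next, $\Re\Psi=uk-\nu\h\ome$. We have $d^\J k=d^\J\ome=0$, $d^\J\h=-\h d^\J$ and $d^\J\nu+\nu d^\J=-\Theta$. Therefore
\begin{equation}\label{eq:flux}
d^\J\Re\Psi=\h_uk+\h\Theta\ome,\qquad \Theta\ome=\tfrac16D\ome+2\ome^2 .
\end{equation}
Using (\ref{eq:div}),
$$
dd^\J\Re\Psi=\left(-\L_u\a-\tfrac12(Du)v\right)+\left(\tfrac1{36}D^2\ome+\tfrac12(Du)v\right)=-\frac{\E}{432}=0 .
$$

\emph{The conditions (\ref{eq:ads}).} The spinor $\Phi$ is annihilated by $r\partial_r+i\xi$ and $\nu+i\h$. The spinor $\Psi$ is annihilated by $r\partial_r-iu^{-1/2}\h$ and $\xi+iu^{-1/2}\nu$. So the two sections
$$
(r\partial_r\pm i\xi)\mp u^{-1/2}(\nu\pm i\h)
$$
annihilate $\Psi$, and they annihilate $\Phi$ and $\bar\Phi$ respectively. Their real parts $r\partial_r\mp u^{-1/2}\nu$ therefore lie in the two eigenbundles of $\J_\Phi\J_\Psi$. This gives the first two conditions. The third follows from (\ref{eq:flux}).

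The Reeb field is $\xi$. By (\ref{eq:flux}), the D3-brane charge is proportional to $\int_Y\eta\w\ome^2\neq0$.
\end{proof}

\section{A model solution and Tian--Yau spaces}
Define $x:(0,\infty)\to(0,2)$ by
$$
x_t=\frac{8-x^3}{3x},\qquad x(0)=0 .
$$
Near $t=0$, the function $x^3$ is analytic in $t^{3/2}$, and $x^3/8\sim(4t/3)^{3/2}$. Near $t=\infty$, the function $2-x$ is analytic in $e^{-2t}$ with a simple zero.

\begin{proposition}\label{prop:model}
Let $\Lambda>0$ and $H=\Lambda(1-x^3/8)$. On $\{t>0\}\cup Z$, the pair
$$
\g=dq\w dt+dp\w\theta,\qquad \a=(1+H)\,dp\w dt-dq\w\theta
$$
satisfies the local conditions of admissibility, and $\Xi=0$.
\end{proposition}
\begin{proof}
The form $H\,dp\w dt$ is smooth across $Z$, and $v=2H\vol$ is a volume form. We have $h=-\log H$ and $h_t=x$, so $X=xQ$. Hence
\begin{equation}\label{eq:model}
A_1=-d(x\theta),\qquad U=\frac{nxx_t}{H}=\frac{8n}{3\Lambda},\qquad A_2=2UH\,dt\w dp .
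\end{equation}
Thus $U$ is a positive constant and $i_XA_2=0$.
\end{proof}

This solution is singular at $t=0$. We shall replace the singularity by $M=S\setminus Z$, where $(S,Z,\Ome)$ is as in Theorem \ref{th:main}.

The residue of $\Ome$ gives a flat coordinate $p'+iq$ on $Z$. Write the normal bundle of $Z$ as $(\mathbb R_s\times\Sigma)\cup Z$, with $d\theta=n_0\,dp'\w dq$, and put $\Ome_\infty=(dp'+i\,dq)\w(ds+i\theta)$. We use two classes of objects on $\{s\ge s_0\}$.
\begin{itemize}
\item A tensor belongs to $\cS$ if its components in the coframe $ds,\theta,dp',dq$, and all their derivatives along the dual frame, are $O(s^{-j})$ for every $j$. We write $\equiv$ for equality modulo $\cS$.
\item A function belongs to $\cO$ if it is congruent to a function of $s$ all of whose derivatives grow at most polynomially.
\end{itemize}

\begin{theorem}[\cite{TY}, \cite{He}; see {\cite[\S3]{HSVZ}}]\label{th:TY}
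There is a function $h_0$ on $M$ such that $\ome_0=dd^ch_0$ is a complete K\"ahler form with $\ome_0^2=\kappa(\Im\Ome)^2$ for a constant $\kappa$. For a suitable origin of $s$, a tubular neighbourhood of $Z$ identifies the end of $M$ with $\{s\ge s_0\}$ in such a way that $\Ome\equiv\Ome_\infty$ and $h_0\equiv(4s/3)^{3/2}$.
\end{theorem}

Here $\kappa=8n_0/3$. The errors in fact decay exponentially in $s^{1/2}$. We use $\cS$ and $\cO$ also for smooth objects on $M$ with the stated behaviour on the end.

Integrating from $s=\infty$ shows that a closed form in $\cS$ has a primitive in $\cS$ on the end. By Moser's argument we can therefore change the identification, by a map which differs from the identity by a term in $\cS$, so that $\Im\Ome=\Im\Ome_\infty$ on the end. We do so from now on. Let $\Delta g=2\,dd^cg\w\ome_0/\ome_0^2$.

\begin{lemma}\label{lem:poisson}
For $F\in\cS$ there is a function $g$ with $\Delta g=F$ and $g\equiv\lambda s^{1/2}$ for a constant $\lambda$. If $\int_MF\ome_0^2=0$, we can take $\lambda=0$. The map $\Delta:\cO\to\cO$ is surjective.
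\end{lemma}
\begin{proof}
Put $y=s^{1/2}$. The Dirichlet form on the end is uniformly equivalent to
$$
\int\left(g_y^2+|\nabla^{\rm hor}g|^2+y^2(Rg)^2\right)dy\,d\mu_\Sigma .
$$
Suppose $\int F\ome_0^2=0$. Hardy's inequality in $y$ and the Riesz theorem give a solution $g$ of finite energy. Local elliptic estimates hold with constants polynomial in $y$, so the derivatives of $g$ grow at most polynomially. Hence $\Delta_\infty g\in\cS$, where $\Delta_\infty$ is the Laplacian of the asymptotic model.

The mean $\bar g$ of $g$ over $\Sigma$ satisfies $\bar g_{yy}\in\cS$ and $\bar g_y\in L^2$. So $\bar g$ is congruent to a constant, which we subtract. The Poincar\'e inequality on $\Sigma$ bounds $g-\bar g$ by its gradient on each slice. Testing the equation against $y^{2j}(g-\bar g)$, with cutoffs, shows by induction on $j$ that $\int y^{2j}|\nabla(g-\bar g)|^2<\infty$. Elliptic estimates now give $g\in\cS$.

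For general $F$, extend $y$ smoothly to $M$ and note that $\Delta y\in\cS$ has nonzero integral. For the last claim, solve for the part depending only on $s$ by two integrations, and apply the first claim to the remainder.
\end{proof}

\section{Approximate solutions}
For small $\e>0$ and bounded $c$, we relate the two sets of coordinates by
\begin{equation}\label{eq:scale}
t=\e^2(s+c),\qquad p=\e^2p',\qquad n=n_0\e^{-2},\qquad \Lambda=\e^{-4}-1 .
\end{equation}
The model of Proposition \ref{prop:model} becomes $\g=\e^2\Im\Ome_\infty$ and
\begin{equation}\label{eq:W}
\a_c=\Re\Ome_\infty+\e^3W(\e,s+c)\,dp'\w ds,\qquad W(\e,s)=-\frac{(1-\e^4)\,x(\e^2s)^3}{8\e^3}.
\end{equation}
The function $W$ is smooth up to $\e=0$. Its Taylor coefficients in $\e$ are sums of powers of $s$, and $W(0,s)=-(4s/3)^{3/2}$.

On $M$ we take $\g=\e^2\Im\Ome$ and $\a=\Re\Ome+\e^3b$, where $b$ is closed and $b\w\Im\Ome=0$. Let $X'_g$ and $\L'_g$ refer to the symplectic form $\Im\Ome$. Then $h=\text{const}+\e^3\hat h$, where
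$$
\hat h=-\e^{-3}\log\left(1+\e^3\,\frac{2\Re\Ome\w b+\e^3b^2}{(1-\e^4)(\Im\Ome)^2}\right).
$$
Put $\hat A_j=(\L'_{\hat h})^j\a$ and $\hat U=\hat A_1^2/v$. Then $A_j=\e^j\hat A_j$, $U=\e^2\hat U$, and
\begin{equation}\label{eq:inner}
\Xi=\e^3\,i_{X'_{\hat h}}\hat A_2+3\,i_{X'_{\hat U}}\a .
\end{equation}
These expressions are smooth at $\e=0$.

Take $b=\L'_\varphi\ome_0$ for a function $\varphi$. Then $\Re\Ome\w b=\ome_0\w dd^c\varphi$, so at $\e=0$
$$
\hat h=-\kappa\Delta\varphi,\qquad \hat A_1=-dd^c\hat h,\qquad \hat U=\frac{(dd^c\hat h)^2}{(\Im\Ome)^2},\qquad \E=-3\,dd^c\hat U .
$$
If $\hat h=h_0$, then $\hat U=\kappa$ and $\E=0$. The linearization of $\E\w\hat A_1$ in $\varphi$ at this point is $-\frac32\kappa^2(\Delta^3\dot\varphi)\,\ome_0^2$.

\begin{lemma}\label{lem:formal}
There are formal series $c=\sum_{j\ge1}c_j\e^j$ and $\varphi=\sum_{j\ge0}\varphi_j\e^j$, with $\varphi_j\in\cO$ and $\kappa\Delta\varphi_0=-h_0$, such that $\a=\Re\Ome+\e^3\L'_\varphi\ome_0$ satisfies $\a\equiv\a_c$ and $\E\w\hat A_1=0$ to all orders in $\e$.
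\end{lemma}
\begin{proof}
For $\varphi\in\cO$ we have $\L'_\varphi\ome_0\equiv\kappa\Delta\varphi\,dp'\w ds$. So the first condition reads $\kappa\Delta\varphi\equiv W(\e,s+c)$. Lemma \ref{lem:poisson} gives $\varphi_0$.

Suppose that the terms of order less than $j$ have been found. Put $c_j=0$ for the moment, and choose $\varphi_j\in\cO$ satisfying the first condition at order $j$. The model has $\Xi=0$, so the coefficients of (\ref{eq:inner}) up to order $j$ lie in $\cS$. Since $\E\w\hat A_1=d(\Xi\w\hat A_1)$, its coefficient of order $j$ is $F\ome_0^2$ with $F\in\cS$ and $\int F\ome_0^2=0$.

By Lemma \ref{lem:poisson} we solve successively
$$
\tfrac32\kappa^2\Delta g_1=F,\qquad \Delta g_2=g_1,\qquad \Delta g_3=g_2,
$$
with $g_1\in\cS$, $g_2\equiv\lambda s^{1/2}$ and $g_3\in\cO$. Adding $g_3$ to $\varphi_j$ removes $F$. It changes $\Delta\varphi_j$ by $\lambda s^{1/2}$ modulo $\cS$. As $\partial_sW(0,s)$ is a nonzero multiple of $s^{1/2}$, a unique choice of $c_j$ restores the first condition.
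\end{proof}

Let $S_\e=M\cup Z$ be the compactification with fibre norm $e^{-t}$. We identify it with the fixed manifold $S$ by a reparametrization of $s$ which compresses the region $\{s\ge s_0,\ t\le1\}$ to a fixed collar. Sobolev norms $\|\cdot\|_k$ refer to a fixed metric on $S$.

A quantity is called \emph{tame} if it is $O(\e^{-C})$, with an exponent $C$ independent of the integer $N$ below. For tensors we require this of the derivatives up to order $20$. Implied constants may depend on $N$, and $o(1)$ refers to $\e\to0$ with $N$ fixed.

\begin{proposition}\label{prop:approx}
Fix $N$, let $\delta>0$ be sufficiently small, and put $\ell=\e^{-\delta}$. For small $\e$ there is an admissible pair $(\a,\g)$ on $S_\e$, with $\g=\e^2\Im\Ome$, such that:
\begin{enumerate}
\item On $\{s\ge2\ell\}\cup Z$ it is the model solution.
\item On $\{s\le4\ell\}$, including the compact part of $M$, the differences
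$$
\a-\Re\Ome,\quad \e^{-3}dh-dh_0,\quad \e^{-1}A_1+\ome_0,\quad \e^{-2}A_2+\L'_{h_0}\ome_0,\quad \e^{-2}U-\kappa
$$
tend to zero uniformly in the Tian--Yau metric.
\item The tensors $v^{\pm1}$, $U^{\pm1}$, $\g^{-1}$, $X$, $A_1$, $A_2$ and the conformal structure are tame. So are $w(\a+i\g)$ near $Z$ and $\a+i\g$ away from $Z$.
\item $\|\E\w A_1\|_4=O(\e^N)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Truncate the series of Lemma \ref{lem:formal} at order $N'$. On the end, the resulting form is
$$\Re\Ome_\infty+\e^3W_{N'}\,dp'\w ds+e .$$
Here $W_{N'}$ is the Taylor polynomial of $W(\e,s+c)$, and $e$ is a polynomial in $\e$ with coefficients in $\cS$ such that $de=0$ and $e\w\Im\Ome=0$. Write $e=d\lambda$, and then $\lambda\w\Im\Ome=d\varpi$, with $\lambda,\varpi\in\cS$.

Let $\chi(s)$ be a cutoff equal to $1$ for $s\le\ell$ and to $0$ for $s\ge2\ell$. Define the $1$-form $\lambda_\chi$ by $\lambda_\chi\w\Im\Ome=d(\chi\varpi)$. On the end, put
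$$
\a=\Re\Ome_\infty+\e^3\left(\chi W_{N'}+(1-\chi)W(\e,s+c)\right)dp'\w ds+d\lambda_\chi .
$$
This form is closed, satisfies $\a\w\g=0$, and agrees with the truncated series for $s\le\ell$.

On $\{s\le\ell\}$, Taylor's formula bounds $\E\w\hat A_1$ and its first derivatives up to any fixed order by $O(\e^{N'+1}\ell^{K})$, where $K$ depends only on $N'$ and that order. On $\{\ell\le s\le4\ell\}$, the form $\a$ differs from the model by $O(\e^{N'+4}\ell^K)+O(\ell^{-j})$ for every $j$, again with derivatives. The same expansions bound the differences in (2) by $O(\e\ell^K)+o(1)$.

Choose $\delta$ with $\ell^K\le\e^{-1/2}$. Then (1) and (2) hold, and they imply admissibility. These estimates and the explicit model give (3). Passing to the fixed metric costs a tame factor, so (4) holds for $N'$ large.
\end{proof}

\section{Preliminary estimates for the main theorem}
In this section $(\a,\g)$ is the pair of Proposition \ref{prop:approx}. For a $2$-form $e$, let $|e|^2$ be the $4$-form $e^+\w e^+-e^-\w e^-$. If $e$ is exact, then
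\begin{equation}\label{eq:hodge}
\int|e|^2=2\int|e^+|^2,\qquad \|e\|_k\le\e^{-C}\|e^+\|_k\quad(k\le8).
\end{equation}
The inequality follows from the equality and the elliptic estimate for $d^+\oplus d^*$. Here and below, elliptic estimates with tame coefficients and tame ellipticity have tame constants. This is seen by freezing coefficients on balls of radius $\e^C$.

Since $b^+(S)=1$, the harmonic self-dual forms are the multiples of $A_1$. So for each function $a$ with $\int av=0$ there is a unique exact form $b=b(a)$ such that
\begin{equation}\label{eq:gauge}
b\w\g=0,\qquad b\w A_1=0,\qquad b\w\a=-\tfrac12av .
\end{equation}
Its self-dual part is $-\frac a2(v/\a^2)\a$. This is smooth, because $H\a$ is smooth near $Z$.

We vary $\a$ in the direction $b$, so that $\dot h=a$. Using $D\L_g=\L_{Dg}+\L_gD$, we find
$$
\dot A_1=\L_a\a+Db,\qquad \dot A_3=\L_{D^2a}\a+3\L_{Da}A_1+3\L_aA_2+D^3b .
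$$
By (\ref{eq:gauge}) we have $A_1\w Db=-A_2\w b$, and hence
$$
\dot U=Ua+2(A_1\w\L_a\a-A_2\w b)/v .
$$
Thus $\dot\E=d\vartheta$, where $F=D^2a+3\dot U$ and
\begin{equation}\label{eq:theta}
\vartheta=i_{X_F}\a+3\,i_{X_{Da}}A_1+3\,i_{X_a}A_2+3\,i_{X_U}b+i_XD^2b .
\end{equation}
Put $\|a\|^2=\int a^2A_1^2$, and define
\begin{align}\label{eq:Q}
\Q(a)={}&\tfrac12\int(Da)^2v+3\Dir(a)-\tfrac32\|a\|^2\\
&+3\int U\,b\w b+6\int a\,A_2\w b+\int dh\w i_Xb\w Db .\notag
\end{align}
The next lemma is our version of the moment map pairing.

\begin{lemma}\label{lem:pair}
We have $\Q(a)\le\e^{-C}\|\dot\E\|_4\|a\|_8$.
\end{lemma}
\begin{proof}
Write $b=d\lambda$ and $\vartheta=dG+\vartheta'$, with $\lambda$ and $\vartheta'$ coclosed for the fixed metric. Since $b_1(S)=0$, their $C^2$ norms are bounded by tame multiples of $\|a\|_8$ and $\|\dot\E\|_4$ respectively.

Let $\lambda_p\,dp+\lambda_q\,dq$ be the restriction of $\lambda$ to $Z$. Integrals over $Z$ are taken against $dp\w dq$. Stokes' theorem on $\{t\le T\}$, with $T\to\infty$, gives
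$$
0=\int b\w\a=-2\pi\int_Z\lambda_p,\qquad 0=\int b\w\g=-2\pi\int_Z\lambda_q .
$$
So $\lambda|_Z$ has no harmonic part. After adding an exact form to $\lambda$, we may assume that $\lambda_p=-Qm$ and $\lambda_q=Pm$ for a function $m$ on $Z$. The $C^0$ norms of $\lambda$ and $m$ are still bounded by $\e^{-C}\|a\|_8$.

If $A$ is a closed $2$-form with $A\w\g=0$, then
$$
\lambda\w i_{X_g}A\w\g=d(g\,\lambda\w A)-g\,A\w b .
$$
Apply this to the five terms of (\ref{eq:theta}). Only the first leaves a boundary term at $Z$, since only $\a$ has a pole. We get
$$
\int\lambda\w\vartheta\w\g=-2\pi\int_ZF\lambda_p-\int\left(F\a+3aA_2+3Ub+hD^2b\right)\w b .
$$
As $Dh=0$, we have $\int hD^2b\w b=-\int h(Db)^2=\int dh\w i_Xb\w Db$. Substituting $F$ and (\ref{eq:gauge}), we see that the last integral in the display is $\Q(a)$. Also $\int\lambda\w dG\w\g=2\pi\int_ZG\lambda_q$. Therefore
$$
\Q(a)=-2\pi\int_Zm\,(QF-PG)-\int\lambda\w\vartheta'\w\g .
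$$

On $Z$ we have $X=2Q$ and $b|_Z=(P^2+Q^2)m\,dp\w dq$. The $dp$-component of (\ref{eq:theta}) on $Z$ thus reads
$$
PG+\vartheta'(P)=QF-8Q^2(P^2+Q^2)m .
$$
It follows that
$$
\Q(a)=-16\pi\int_Z|\nabla Qm|^2-2\pi\int_Zm\,\vartheta'(P)-\int\lambda\w\vartheta'\w\g .
$$
The first term is nonpositive. The others have the required bound, since the $L^1$ norm of $\g$ is tame.
\end{proof}

We now bound $\Q$ from below. Put
$$
\|a\|_*^2=\Dir(a)+\int(Da)^2v+\|a\|^2 .
$$
Let $K=\{s\le2\ell\}$, including the compact part of $M$, and let $V$ be its complement in $S$. Let $U_0=8n/(3\Lambda)$. Then $U=U_0$ on $V$, and $U/U_0\to1$ uniformly on $K$. We take $\delta$ so small that the finitely many powers of $\ell$ occurring below are $o(\e^{-1})$.

\begin{lemma}\label{lem:gap}
If $\int av=0$, then
$$
\int_Ka^2A_1^2\le o(1)\|a\|_*^2,\qquad \Dir(a)\ge\tfrac52\|a\|^2-o(1)\|a\|_*^2 .
$$
\end{lemma}
\begin{proof}
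On $V$ we have $A_1^2=2nxx_t\vol$ and $(Da)^2v=2Hx^2(Qa)^2\vol$. By (\ref{eq:Xg}) and (\ref{eq:model}), the integrand of $\Dir(a)$ is
\begin{equation}\label{eq:density}
\left[nx\,a_t^2+nx(1+H)(Ra)^2+x_t(Pa)^2+x_t(1+H)(Qa)^2\right]\vol .
\end{equation}
Let $x_1=o(1)$ be the value of $x$ on $\partial K$. Let $\bar a(x)$ be the mean of $a$ over the level sets in $V$. Extend $\bar a$ by the constant $\bar a(x_1)$, both to $K$ and to $[0,x_1]$.

We claim that $\|a-\bar a\|\le o(1)\|a\|_*$. The frame $\e^2P,Q,R$ of $\Sigma$ is independent of $\e$. Consider the coefficients of $(\e^2Pa)^2$, $(Qa)^2$ and $(Ra)^2$ in $\Dir(a)+\int(Da)^2v$, divided by $nxx_t$. They are at least
$$
\frac{\e^{-4}}{nx},\qquad \frac{1+\Lambda}{nx},\qquad \frac{3\Lambda x}8 .
$$
For the second we used $Hx^2+3x_t(1+H)=3x_t(1+\Lambda)$. Since $x\ge\e$ on $V$, all three tend to infinity uniformly. The Poincar\'e inequality on $\Sigma$ proves the claim on $V$.

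On $K$ we have $A_1^2\sim\e^2\ome_0^2$, and the integrand of $\Dir$ is comparable to $\e^{-1}|\nabla a|^2\ome_0^2$. The Poincar\'e constant of $(K,\ome_0)$, for functions with mean zero on $\partial K$, is polynomial in $\ell$. So $\int_K(a-\bar a)^2A_1^2\le\e^3\ell^C\Dir(a)$. This proves the claim.

Put $\mu=\int_\Sigma\theta\w d\theta$, which is independent of $\e$. By Stokes' theorem $\int_KA_1^2=\mu x_1^2$. Thus the image of the measure $A_1^2$ may be taken to be $2\mu x\,dx$ on $[0,2]$. By (\ref{eq:density}),
$$
\|\bar a\|^2=2\mu\int_0^2x\,\bar a^2dx,\qquad \Dir(a)\ge\frac\mu3\int_0^2(8-x^3)\,\bar a_x^2\,dx .
$$
In particular $|\bar a(x_1)|\le C\|a\|_*$, which gives the first assertion.

The operator $g\mapsto-x^{-1}((8-x^3)g')'$ preserves the polynomials in $x^3$, which are dense in $L^2(x\,dx)$. It is symmetric on them, with eigenvalues $3j(3j+2)=0,15,\dots$. Expanding in its eigenfunctions gives $\int(8-x^3)g'^2\ge15\int xg^2$ whenever $\int xg=0$. Finally, $\int av=0$ and $U/U_0\to1$ imply $|\int x\bar a\,dx|\le o(1)\|a\|_*$. The second assertion follows.
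\end{proof}

\begin{proposition}\label{prop:coercive}
For small $\e$ and all $a$ with $\int av=0$, we have $\Q(a)\ge\frac15\|a\|_*^2$.
\end{proposition}
\begin{proof}
In this proof $c$ denotes the exact form $Db$. By (\ref{eq:gauge}),
\begin{equation}\label{eq:c}
c\w\g=0,\qquad c\w\a=-\tfrac12(Da)v,\qquad c\w A_1=-A_2\w b .
\end{equation}
We have $|b^+|^2\le a^2v/4$. By (\ref{eq:model}) and Proposition \ref{prop:approx}(2), we also have $|A_2|^2\le CUA_1^2$ with $C$ independent of $\e$. Here we use that $\L'_{h_0}\ome_0$ is bounded on $M$, being asymptotic to a constant multiple of $ds\w dp'$. Hence (\ref{eq:hodge}) gives
\begin{equation}\label{eq:bc}
U_0\int|b|^2\le C\|a\|^2,\qquad \int|c|^2\le C\|a\|_*^2 .
\end{equation}

On $V$, write any $2$-form $e$ with $e\w\g=0$ as
$$
e=e_1\,dp\w dt+e_2\,dq\w\theta+e_3(dq\w dt-dp\w\theta)+e_4\,dt\w\theta+e_5\,dp\w dq .
$$
Then $((1+H)e_2^2+e_3^2)\vol\le|e|^2$, and
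\begin{equation}\label{eq:comp}
\begin{aligned}
e\w e&=2(e_4e_5-e_1e_2-e_3^2)\vol,& e\w\a&=(e_1-(1+H)e_2)\vol,\\
e\w A_1&=-(x_te_5+nxe_4)\vol,& e\w A_2&=2U_0He_2\vol .
\end{aligned}
\end{equation}
We estimate the three terms in the second line of (\ref{eq:Q}).

\emph{Step 1: the first two terms.} Since $\int b\w b=0$, we have $\int Ub\w b=o(1)\|a\|^2$. By (\ref{eq:gauge}) and (\ref{eq:comp}), $b_1=(1+H)b_2-Ha$ and $b_4b_5\le0$. So on $V$
$$
Hab_2\vol\ge Hb_2^2\vol+\tfrac12b\w b .
$$
Now $U_0\int_Vb\w b=-U_0\int_Kb\w b\ge-U_0\int_K|b^+|^2$. By Lemma \ref{lem:gap} and (\ref{eq:bc}), the last quantity and $\int_KaA_2\w b$ are both $o(1)\|a\|_*^2$. Therefore
\begin{equation}\label{eq:step1}
3\int Ub\w b+6\int aA_2\w b\ge12U_0\int_VHb_2^2\vol-o(1)\|a\|_*^2 .
\end{equation}

\emph{Step 2: localizing the last term.} Let $\zeta(s)$ increase from $0$ at $s=2\ell$ to $1$ at $s=4\ell$, with $|\zeta_s|\le1/\ell$. On $\{s\le4\ell\}$ we have $|dh||X|\le\e^4\ell^C$, whereas $U_0^{1/2}$ is comparable to $\e$. By (\ref{eq:bc}), the last term of $\Q$ differs by $o(1)\|a\|_*^2$ from
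$$
I(b)=\int\zeta\,dh\w i_Xb\w Db .
$$
On $V$ write $b=b^0+b^\perp$, where $b^0$ is the average over the circle action generated by $R$. The model is invariant under this action. So $I(b)=I(b^0)+I(b^\perp)$, and each part is closed and satisfies (\ref{eq:gauge}) with the corresponding part of $a$. We treat the two parts separately and omit the superscripts.

\emph{Step 3: the invariant part.} We have $i_Qb=b_2\theta+b_3dt-b_5dp$, so
$$
dh\w i_Xb\w Db=x^3\left(nb_2^2+b_2Qb_5-b_5Qb_2\right)\vol .
$$
The $dt\w\theta\w dq$ component of $db=0$ gives $\partial_tb_2=Qb_4=-\frac{x_t}{nx}Qb_5$. We integrate by parts along $Q$ and then in $t$:
$$
I(b^0)\ge-\int\frac{\zeta nx^4}{x_t}\,\partial_t(b_2^2)\vol=\int\partial_t\!\left(\frac{\zeta nx^4}{x_t}\right)b_2^2\vol\ge0 .
$$
Indeed $x^4/x_t=3x^5/(8-x^3)$ is increasing. There is no boundary term: $b_2=b(Q,R)$ is smooth, invariant and zero on $Z$, so $b_2=O(e^{-2t})$, while $1/x_t=O(e^{2t})$.

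\emph{Step 4: the remaining part.} The Lie derivative along $R$ is invertible on forms of average zero. Its inverse has norm at most $1$ on $L^2$ of each circle. Let $\tilde c$ be the image of $c$ under this inverse, so that $c=d\,i_R\tilde c$.

The form $i_Xb-i_R\tilde c$ is closed with average zero, hence exact. Since $\zeta dh$ and $c$ are closed, we may replace $i_Xb$ by $i_R\tilde c$ in $I$. We have
$$
dt\w i_R\tilde c\w c=(\tilde c_3c_2-\tilde c_2c_3)\vol,
$$
and on each circle this has the same integral as $2\tilde c_3c_2\vol$. As $dh=x\,dt$ with $x\le2$,
\begin{equation}\label{eq:perp}
|I(b^\perp)|\le2\int\zeta\,(c_2^2+c_3^2)\vol .
\end{equation}
In the same way $\int\zeta\,c\w c=-2\int\zeta_t\tilde c_3c_2\vol$. This is $o(1)\|a\|_*^2$ by (\ref{eq:bc}), because $|\zeta_t|(1+H)^{-1/2}=O(1/\ell)$.

By (\ref{eq:c}) and (\ref{eq:comp}), we have $c_1=(1+H)c_2-HDa$ and $x_tc_5+nxc_4=2U_0Hb_2$. Since $nxx_t=U_0H$, the second relation implies $c_4c_5\le U_0Hb_2^2$. Thus
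\begin{align*}
(c_2^2+c_3^2)\vol&=\left(Hc_2Da-Hc_2^2+c_4c_5\right)\vol-\tfrac12c\w c\\
&\le\left(\tfrac14H(Da)^2+U_0Hb_2^2\right)\vol-\tfrac12c\w c .
\end{align*}
Insert this in (\ref{eq:perp}). Passing back to the full $a$ and $b$ only increases the $L^2$ norms, so
\begin{equation}\label{eq:step4}
|I(b^\perp)|\le\tfrac14\int(Da)^2v+2U_0\int_VHb_2^2\vol+o(1)\|a\|_*^2 .
\end{equation}

Combining (\ref{eq:step1}), Step 3 and (\ref{eq:step4}), we obtain
$$
\Q(a)\ge\tfrac14\int(Da)^2v+3\Dir(a)-\tfrac32\|a\|^2-o(1)\|a\|_*^2 .
$$
Lemma \ref{lem:gap} completes the proof.
\end{proof}

\section{Proof of the main theorem}
Let $(\a^*,\g)$ be the pair of Proposition \ref{prop:approx}, and mark the objects attached to it with a star. For small $a\in H^8$ with $\int av^*=0$, let $\mathsf S(a)$ be the $4$-form $\E\w A_1$ of the pair $(\a^*+b(a),\g)$. It lies in $H^4$ and has integral zero.

We have $v=(1-a)v^*+b^2$ and $h=h^*-\log(v/v^*)$. Since $H^4$ is an algebra, $\mathsf S$ is smooth on a ball of radius $\e^C$, with tame second derivative. Also $\|\mathsf S(0)\|_4=O(\e^N)$. Hence $\|\E^*\|_4=O(\e^{N-C})$, by Lemma \ref{lem:scalar} and (\ref{eq:hodge}).

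\medskip
\emph{The linearization.} It is $\mathsf S'a=\dot\E\w A_1^*+\E^*\w\dot A_1$. Put $\mathsf Lg=A_1^*\w\L_g\a^*/v^*$. The map $a\mapsto b(a)$ has order zero, so (\ref{eq:theta}) gives
$$
\mathsf S'a=\mathsf L(D^2+6\mathsf L)a\cdot v^*+(\text{terms of order at most }3).
$$
By (\ref{eq:dir}), the symbol of $\mathsf L$ is definite and has the same sign as that of $D^2$. So $\mathsf S'$ is elliptic of index zero, and
\begin{equation}\label{eq:ell}
\|a\|_8\le\e^{-C}(\|\mathsf S'a\|_4+\|a\|_0).
\end{equation}
The index is still zero after imposing the integral condition on the source and on the target.

Differentiating the identities of Lemma \ref{lem:scalar} gives $\dot\E\w\g=0$ and $\dot\E\w\a^*=-\E^*\w b$. Together with $\mathsf S'a$, these determine the self-dual part of the exact form $\dot\E$. By (\ref{eq:hodge}),
$$
\|\dot\E\|_4\le\e^{-C}\left(\|\mathsf S'a\|_4+\e^N\|a\|_8\right).
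$$
Lemma \ref{lem:pair} and Proposition \ref{prop:coercive} now give
$$
\|a\|_0^2\le\e^{-C}\left(\|\mathsf S'a\|_4+\e^N\|a\|_8\right)\|a\|_8 .
$$
The exponents $C$ are independent of $N$. For $N$ large, (\ref{eq:ell}) therefore yields $\|a\|_8\le\e^{-C}\|\mathsf S'a\|_4$. So $\mathsf S'$ is an isomorphism with tame inverse.

\medskip
\emph{The solution.} Increase $N$ if necessary. The contraction principle then gives $a$ with $\mathsf S(a)=0$ and $\|a\|_8=O(\e^{N-C})$.

We check that it is smooth. Both $b$ and $h-h^*$ are of class $C^5$. Substitute $a=1-e^{h^*-h}+b^2/v^*$ in (\ref{eq:gauge}). Since $b$ is small, this gives a first order elliptic system for the coclosed primitive of $b$. So $b$ is as regular as $h-h^*$ in the H\"older scale. On the other hand, $\mathsf S=0$ is a quasilinear elliptic equation of order four for $h-h^*$, in which $b$ appears with at most three derivatives. So $h-h^*$ has one more derivative than $b$. By iteration both are smooth.

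The pair $(\a^*+b,\g)$ is admissible, and $\E=0$ by Lemma \ref{lem:scalar}. The line bundle associated with $Z$ is $K_S^{-1}$. Proposition \ref{prop:lift} thus gives a solution on $\AdS\times Y$ with property (1) and nonzero D3-brane charge. Property (3) follows from Proposition \ref{prop:approx}(2) and the bound on $a$.

It remains to consider the three-form flux. Let $\mathsf F=d^\J\Re\Psi$. By (\ref{eq:flux}), $\mathsf F_1=-\Xi/432$ and $i_\xi\mathsf F_3=-A_2/72$. Along $x=1$ the form $B$ is tame, $\Xi=O(\e^{N-C})$, and $A_2=2U_0H\,dt\w dp+O(\e^{N-C})$. Hence the RR three-form $\mathsf F_3\pm B\w\mathsf F_1$ is nonzero there. This proves Theorem \ref{th:main}.\qed

\section{Examples}
\begin{corollary}
Let $S$ be the blow-up of $\mathbb CP^2$ at one or two points. Then $Y$ carries smooth supersymmetric $\AdS$ solutions whose Reeb flow is not conjugate to the Reeb flow of any Sasaki--Einstein metric.
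\end{corollary}
\begin{proof}
Otherwise the quotient by the flow would be a K\"ahler--Einstein del Pezzo surface diffeomorphic to $S$. By its intersection form it would again be the blow-up of $\mathbb CP^2$ at one or two points. This contradicts Theorem \ref{th:tian}.
\end{proof}

In particular, these solutions cannot be reached from a Sasaki--Einstein solution by a deformation preserving the Reeb field, such as those considered in \cite{LM}, \cite{AGGPW}, \cite{APTW}.

\begin{example}
If $S$ has degree $d$, then $\int_SA_1^2=4\mu=16\pi^2d$. So the contact volume, which determines the central charge \cite{GGPSW}, is
$$
\tfrac12\int_Y\eta\w\ome^2=\frac{\pi^3d}{27}.
$$
For the two surfaces of the corollary it is $8\pi^3/27$ and $7\pi^3/27$.
\end{example}

\begin{example}
Let $S=\mathbb CP^2$ and let $Z$ be any smooth cubic. The solutions lift to $\AdS\times S^5$, where they have the Reeb field and the contact volume of the round sphere. They are far from the round solution. Indeed $e^{-h}=v/\g^2$, which measures the size of the Poisson tensor $\g^{-1}$ and vanishes in the Sasaki--Einstein case, is of order $\e^{-4}$ on compact subsets of $S\setminus Z$.
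\end{example}

\begin{remark}
In the last example the construction depends on the modulus of $Z$, the phase of $\Ome$, and $\e$. These four real parameters match in number the two complex couplings of Leigh and Strassler \cite{LS}. We expect the solutions to be dual to those theories at large deformation. We have not proved that they are connected to the round solution, and we have not identified the dual superpotential.
\end{remark}

\end{document}
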